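# The sharp threshold for uniqueness of weak solutions of fractal conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alibaud and Andreianov showed that the Burgers equation with diffusion of order λ < 1 has a bounded initial datum with two weak solutions. We determine exactly when bounded weak solutions are unique, for every C¹ flux, in every dimension and for every bounded datum. If λ < 1 and the flux is not affine, every datum has a continuum of weak solutions. At the critical order λ = 1, every bounded weak solution is Hölder continuous for positive times and equals the entropy solution, without any smallness, energy or entropy assumption. An explicit example shows that at λ = 1 uniqueness fails if boundedness is weakened to membership in all Lᵖ, 2 ≤ p < ∞.

## 1. Introduction

Let $d\ge1$, $0<\lambda<2$ and $\Lambda=(-\Delta)^{1/2}$, so that
$$\Lambda^\lambda\varphi(x)=c_{d,\lambda}\,\mathrm{p.v.}\!\int\frac{\varphi(x)-\varphi(x+h)}{|h|^{d+\lambda}}\,dh .$$
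For $f:\mathbb R\to\mathbb R^d$, consider
$$\partial_tu+\operatorname{div}f(u)+\Lambda^\lambda u=0\quad\text{in }(0,\infty)\times\mathbb R^d,\qquad u(0)=u_0. \tag{1}$$
A *weak solution* is a function $u$ such that, for all $\varphi\in C_c^\infty([0,\infty)\times\mathbb R^d)$,
$$\iint\big(u\,\partial_t\varphi+f(u)\cdot\nabla\varphi-u\,\Lambda^\lambda\varphi\big)+\int u_0\,\varphi(0)=0. \tag{2}$$

Split $\Lambda^\lambda=\Lambda^\lambda_{\le r}+\Lambda^\lambda_{>r}$ according to the size of $|h|$. A bounded function $u$ is an *entropy solution* if
$$\iint\Big(\eta(u)(\partial_t\varphi-\Lambda^\lambda_{\le r}\varphi)+q(u)\cdot\nabla\varphi-\varphi\,\eta'(u)\Lambda^\lambda_{>r}u\Big)+\int\eta(u_0)\varphi(0)\ge0 \tag{3}$$
for all $r>0$, all test functions $\varphi\ge0$ as above, and all convex $\eta\in C^2$, where $q'=\eta'f'$.

### Previously known results

For $\lambda>1$, bounded weak solutions are unique (Droniou, Gallouët and Vovelle [10]).

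For $\lambda<1$, $d=1$ and $f(u)=u^2/2$, Alibaud and Andreianov [3] proved that uniqueness fails for *some* bounded datum. That datum is a stationary solution with an upward jump. This is the non-uniqueness result quoted in the later account [4], and I know of no stronger one.

For $\lambda=1$, global regularity was proved in various settings by Kiselev, Nazarov and Shterenberg [12], Dong, Du and Li [9], Miao and Wu [13], Chan and Czubak [5], Silvestre [15], and Constantin and Vicol [7]. Albritton and Beekie [1] treat entropy solutions with arbitrary bounded data. These results concern regular solutions, limits of regularizations, or solutions satisfying an entropy or viscosity condition. They do not exclude further bounded solutions of (2). To my knowledge, that question was open even for the one-dimensional Burgers equation.

### New results

**Theorem A.** *Let $0<\lambda<1$ and $u_0\in L^\infty(\mathbb R^d)$.*

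*(a) If $f$ is continuous and not affine, then (1) has a continuum of bounded weak solutions.*

*(b) Let $d=1$ and $f(u)=u^2/2$, and let $\bar u$ be the entropy solution. Let $I\subset(0,\infty)$ be a nonempty open interval, and let $\kappa:I\to(0,\infty)$ be bounded and continuous. Then there is a continuum of weak solutions with $|u-\bar u|\le\kappa(t)$ for $t\in I$ and $u=\bar u$ for $t\notin I$.*

In particular, the zero datum has nonzero solutions of arbitrarily small amplitude with compact support in time.

**Theorem B.** *Let $\lambda=1$, $f\in C^1(\mathbb R;\mathbb R^d)$ and $u_0\in L^\infty(\mathbb R^d)$. Then the entropy solution is the only bounded weak solution of (1).*

*Moreover, let $u$ be any distributional solution of the equation on $(0,\infty)\times\mathbb R^d$ with $|u|\le K$. Then, for every $\gamma\in(0,1)$,*
$$|u(t+s,x+h)-u(t,x)|\le C(d,f,K,\gamma)\Big(\frac{s+|h|}{t}\Big)^{\gamma}\qquad(t>0,\ s\ge0). \tag{4}$$

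**Corollary C.** *Let $f\in C^1$, $u_0\in L^\infty(\mathbb R^d)$ and $0<\lambda<2$. Problem (1) has more than one bounded weak solution if and only if $\lambda<1$ and $f$ is not affine.*

Boundedness in Theorem B cannot be weakened to integrability of all finite orders.

**Theorem D.** *Let $\lambda=d=1$ and $f(u)=u^2/2$. The function*
$$U(x)=\frac2\pi\operatorname{sgn}(1-x^2)\,\log\Big|\frac{x-1}{x+1}\Big|$$
*is a stationary weak solution. With $u_0=U$, problem (1) has two weak solutions in $\bigcap_{2\le p<\infty}L^\infty(0,\infty;L^p(\mathbb R))$.*

### Tools and sources

Besides standard analysis, we use two published results.

* **(E)** (Alibaud [2].) If $\lambda\le1$, $f$ is locally Lipschitz and $u_0\in L^\infty(\mathbb R^d)$, there is exactly one entropy solution. It is a weak solution and lies in $C([0,\infty);L^1_{\rm loc})$.
* **(O)** ([3, Proposition 3.1].) In the setting of Theorem A(b), $\partial_x\bar u(t)\le1/t$ for every $t>0$. The different normalization of $\Lambda^\lambda$ in [3] is removed by the scaling $u(rt,rx)$.

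Theorem A adapts the Baire category form of convex integration of De Lellis and Székelyhidi [8].

The main new ingredient of Theorem B is Lemma 3.2, a logarithmic estimate valid for arbitrary bounded distributional solutions. Its proof uses harmonic extensions in the style of classical Littlewood–Paley theory. It gives a Caccioppoli inequality when $u-c$ is small *on one side only*, which is automatic near the infimum of $u$. We combine it with a blow-up argument as in Evans [11], a scaling argument as in Simon [16] and Serra [14], and the commutator estimate of Constantin, E and Titi [6].

Throughout, $z=(t,x)$. The operators $\nabla$, $\operatorname{div}$ and $\Lambda$ act in $x$ unless indicated otherwise.

## 2. Proof of Theorem A

Let $\lambda<1$, let $I\subset(0,\infty)$ be a nonempty open interval, and put $G=I\times\mathbb R^d$. Given bounded functions $u_-\le u_+$ on $G$, define
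$$\Gamma_z=\{(s,f(s)):u_-(z)\le s\le u_+(z)\},\qquad C_z=\operatorname{conv}\Gamma_z\subset\mathbb R^{1+d}.$$
Let $W\subset\mathbb R^{1+d}$ be a linear subspace with $\dim W\ge2$ that contains every $\Gamma_z-\Gamma_z$. Write $B_W(\varrho)$ for its closed ball of radius $\varrho$ centred at $0$.

Call a field $Z:G\to\mathbb R^{1+d}$ *strict* if for each compact $I'\subset I$ there is $\varrho>0$ with
$$Z(z)+B_W(\varrho)\subset C_z\qquad\text{for all }z\in I'\times\mathbb R^d .$$

**Proposition 2.1.** *Let $\bar Z=(\bar u,\bar F)$ be bounded and satisfy (2) with $(\bar u,\bar F)$ in place of $(u,f(u))$. Assume that $\bar F=f(\bar u)$ outside $G$, that $\bar Z$ is strict, and that $\bar Z,u_-,u_+$ are continuous at almost every point of $G$. Then (1) has a continuum of weak solutions with $u_-\le u\le u_+$ in $G$ and $u=\bar u$ outside $G$.*

*Proof.* Write $Y^0$ for the first component of $Y\in\mathbb R^{1+d}$. Let $\mathcal P$ be the space of bounded continuous fields $Y:\mathbb R^{1+d}\to W$ that vanish for $t$ outside a compact subset of $I$ and satisfy
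$$\operatorname{div}_{t,x}Y+\Lambda^\lambda Y^0=0\quad\text{in }\mathcal D'(\mathbb R^{1+d}). \tag{5}$$
Let $X_0$ be the set of strict fields in $\bar Z+\mathcal P$. Let $X$ be its weak closure in $L^2(G,\mu)$, where $d\mu=e^{-|z|}dz$. Strict fields are uniformly bounded, so $X$ is a nonempty compact metrizable space. Put
$$\mathcal J(Z)=\int_G\operatorname{dist}(Z(z),\Gamma_z)^2\,d\mu .$$

For $Z\in X$, the difference $Z-\bar Z$, extended by zero, still satisfies (5), because $\Lambda^\lambda\varphi\in L^1$ for test functions $\varphi$. Hence a zero of $\mathcal J$ in $X$ has the form $(u,f(u))$, where $u$ is a solution as required. We show that there is a continuum of such zeros.

*Step 1: localized waves.* Since $\dim W\ge2$, there is $E\in W\setminus\{0\}$ with $E^0=0$. Given $A\in W$ with $A^0\ne0$, choose $\zeta$ with $\zeta\cdot A=0$ and $\zeta\cdot E=1$. For $\chi\in C_c^\infty(G)$ set
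$$\psi=N^{-1}\chi\sin(N\zeta\cdot z),\qquad Y_N=A\,\partial_E\psi-E\,\big(\partial_A\psi+A^0\Lambda^\lambda\psi\big).$$
Then $Y_N^0=A^0\partial_E\psi$ and $\operatorname{div}_{t,x}Y_N=-A^0\Lambda^\lambda\partial_E\psi$, so $Y_N\in\mathcal P$. Splitting the integral for $\Lambda^\lambda\psi$ at $|h|=1/N$ gives $\|\Lambda^\lambda\psi\|_\infty=O(N^{\lambda-1})$. Therefore
$$Y_N=A\chi\cos(N\zeta\cdot z)+O(N^{\lambda-1})\quad\text{uniformly on }\mathbb R^{1+d}. \tag{6}$$
In particular $\mathcal P\neq\{0\}$. Adding a small multiple of an element of $\mathcal P$ preserves strictness, so $X$ has no isolated points.

*Step 2: for each $Z\in X_0$ there are $Z_N\in X_0$ with*
$$Z_N\rightharpoonup Z,\qquad\liminf_N\|Z_N-Z\|_{L^2(\mu)}^2\ge\frac{\mathcal J(Z)}{8(4d+4)^2}. \tag{7}$$

Put $\mathfrak d(z)=\operatorname{dist}(Z(z),\Gamma_z)$. Let $z_0$ be a continuity point of $Z$ and $u_\pm$ with $\mathfrak d(z_0)>0$. By Carathéodory's theorem, $Z(z_0)$ is a convex combination $\sum_{i=0}^{d+1}\theta_iP_i$ with $P_i\in\Gamma_{z_0}$ and $\theta_0=\max_i\theta_i$.

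For some $i\geq1$, the vector $A=\frac12\theta_i(P_i-P_0)$ has length at least $\mathfrak d(z_0)/(2d+2)$. We have $A^0\ne0$ because $\Gamma_{z_0}$ is a graph, and $Z(z_0)\pm2A\in C_{z_0}$ because $\theta_i\le\theta_0$. Strictness and convexity give $\varrho>0$ with
$$[-A,A]+B_W(2\varrho)\subset C_{z_0}-Z(z_0).$$
The sets $\Gamma_z$, and the convex sets $C_z-Z(z)\subset W$, are Hausdorff-continuous at $z_0$. Comparing support functions, we find that for $z$ near $z_0$
$$[-A,A]+B_W(\varrho)\subset C_z-Z(z),\qquad|A|\ge\frac{\mathfrak d(z)}{4d+4}. \tag{8}$$

By Vitali's covering theorem there are finitely many disjoint closed balls $B_j\subset G$ that carry at least half of $\int\mathfrak d^2d\mu$, and on which (8) holds with some $A_j,\varrho_j$. Choose $\chi_j\in C_c^\infty(B_j;[0,1])$ with $\int\chi_j^2d\mu\ge\mu(B_j)/2$. Let $Z_N-Z$ be the sum of the corresponding waves.

By (6) and (8) inside the balls, and by the strictness of $Z$ outside them, $Z_N$ is strict for large $N$. Also $Z_N\rightharpoonup Z$ and
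$$\|Z_N-Z\|^2_{L^2(\mu)}\to\tfrac12\sum_j|A_j|^2\int\chi_j^2\,d\mu .$$
This proves (7).

*Step 3: Baire's theorem.* The $L^2(\mu)$ norm is lower semicontinuous on $X$, so its continuity points form a dense $G_\delta$ set. Since $X$ has no isolated points, this set has the cardinality of the continuum.

Let $Z$ be a continuity point. Every sequence in $X$ converging weakly to $Z$ then converges strongly. Take $Z_k\in X_0$ with $Z_k\rightharpoonup Z$. By Step 2 and metrizability, there are $\tilde Z_k\in X_0$ with $\tilde Z_k\rightharpoonup Z$ and $\|\tilde Z_k-Z_k\|^2\ge c(d)\mathcal J(Z_k)-1/k$. Both sequences converge strongly to $Z$, so $\mathcal J(Z)=\lim\mathcal J(Z_k)=0$. ∎

**Proof of Theorem A(a).** Choose $K>K'>\|u_0\|_\infty$ such that $f$ is not affine on $[-K,K]$. Take $I=(0,\infty)$ and $u_\pm=\pm K$. Then $C_z=C$ is independent of $z$, and the direction space $W$ of its affine hull has dimension at least 2.

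The relative interior of $C$ projects onto $(-K,K)$. It therefore contains a segment $\{(s,as+b):|s|\le K'\}$ with $a,b\in\mathbb R^d$. Set
$$\bar u(t,x)=(e^{-t\Lambda^\lambda}u_0)(x-at),\qquad\bar F=a\bar u+b .$$
This pair satisfies (2) and is continuous for $t>0$. It takes values in the segment, so it is strict. Proposition 2.1 applies. ∎

**Proof of Theorem A(b).** By (O), we may take $g(t,x)=\bar u(t,x)-x/t$ nonincreasing and right-continuous in $x$. For $|x-x_0|<h$,
$$\frac1h\int_{x_0+h}^{x_0+2h}g(t,y)\,dy\le g(t,x)\le\frac1h\int_{x_0-2h}^{x_0-h}g(t,y)\,dy .$$
Both bounds are continuous in $t$ by (E). So $g$ is continuous at $(t_0,x_0)$ whenever $g(t_0,\cdot)$ is continuous at $x_0$. Hence $\bar u$ is continuous almost everywhere.

Take $W=\mathbb R^2$, $u_\pm=\bar u\pm\kappa$ and $\bar F=\bar u^2/2+1_I\,\kappa^2/4$. Then
$$C_z=\{(\bar u+v,\ \bar u^2/2+\bar uv+y):\ v^2/2\le y\le\kappa^2/2\},$$
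and $\bar Z$ corresponds to $(v,y)=(0,\kappa^2/4)$. Since $\bar u$ is bounded, $\bar Z$ is strict. Proposition 2.1 applies. ∎

## 3. Two linear lemmas at the critical order

From now on $\lambda=1$. Let $p_s(x)=c_d\,s\,(s^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel and $P_s=e^{-s\Lambda}$ the convolution with it. We have
$$|\nabla p_s(x)|\le\frac{C\,p_s(x)}{s+|x|},\qquad|\partial_sp_s|\le\frac{C\,p_s}{s}. \tag{9}$$

**Lemma 3.1.** *Let $I$ be an open interval and $a\in\mathbb R^d$. Let $w,H$ be integrable on $I\times\mathbb R^d$ with weight $(1+|x|)^{-d-1}$ and satisfy, in distributions,*
$$\partial_tw+a\cdot\nabla w+\Lambda w+\operatorname{div}H=0. \tag{10}$$
*Fix $(t_0,x_0)$ and put $\varphi(t,x)=p_{t_0-t}(x-x_0+a(t_0-t))$. Then*
$$\frac d{dt}\int w\varphi\,dx=\int H\cdot\nabla\varphi\,dx\quad\text{in }\mathcal D'(I\cap(-\infty,t_0)). \tag{11}$$
*If $H=0$, then $w$ is smooth, and for almost every $t\in I$ and all $t_0>t$ in $I$,*
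$$w(t_0,x_0)=\int w(t,x)\varphi(t,x)\,dx. \tag{12}$$

*Proof.* We have $\partial_t\varphi+a\cdot\nabla\varphi=\Lambda\varphi$. Test (10) with $\vartheta(t)\xi(x/L)\varphi$, where $\vartheta\in C_c^\infty(I\cap(-\infty,t_0))$ and $\xi$ is a cutoff equal to 1 near 0. This test function and its derivatives up to order two are $O((1+|x|)^{-d-1})$, uniformly in $L\ge1$. Hence so is its image under $\Lambda$. Dominated convergence as $L\to\infty$ gives (11).

If $H=0$, the right side of (12) is thus independent of $t$ outside a null set, and it is smooth in $(t_0,x_0)$. Letting $t_0\downarrow t$ identifies it with $w$. ∎

For $\delta>0$ and $s\ge-\delta$ define
$$\Phi_\delta(s)=(2\delta+s)\log\Big(1+\frac s{2\delta}\Big)-s .$$
Then $\Phi_\delta(0)=\Phi_\delta'(0)=0$ and $\Phi_\delta''(s)=(2\delta+s)^{-1}\le1/\delta$. Below, $\iint$ and $\|\cdot\|_2$ refer to $\mathbb R^{1+d}$.

**Lemma 3.2 (key estimate).** *Let $v$ and $F$ be bounded and compactly supported in $\mathbb R^{1+d}$, with $v\ge-\delta$. Suppose that*
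$$\partial_tv+a\cdot\nabla v+\Lambda v+\operatorname{div}F=g\in L^2(\mathbb R^{1+d}).$$
*Then for every $\ell>0$,*
$$\iint\Phi_\delta(v)\le\frac d2\iint\frac{|F|^2}{2\delta+v}+\frac1\delta\|P_\ell v\|_2^2+\frac{2\ell}\delta\|v\|_2\|g\|_2 .$$

*Proof.* For $y\ge0$ put
$$V=P_yv,\qquad J=P_yF,\qquad R=2\delta+V\ge\delta,\qquad b=J/R,$$
and let $D=(\nabla_x,\partial_y)$. For $y>0$, the functions $V$ and $J$ are harmonic in $(x,y)$. They and all their $(x,y)$-derivatives lie in $L^2\cap L^\infty(\mathbb R^{1+d})$, locally uniformly in $y$. This justifies the differentiations and integrations by parts below. Define
$$S(y)=\iint\Phi_\delta(V),\qquad M(y)=\iint\frac{|J|^2}R,\qquad T(y)=\iint b\cdot\nabla V .$$
All three tend to $0$ as $y\to\infty$, and $S$ and $M$ are continuous at $y=0$.

Harmonicity gives
$$\Delta_{x,y}\Phi_\delta(V)=\frac{|DV|^2}{R},\qquad\Delta_{x,y}\frac{|J|^2}R=\frac2R\,|DJ-b\otimes DV|^2=2R|Db|^2 .$$
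Hence
$$S''=\iint\frac{|DV|^2}R,\qquad M''=2\iint R|Db|^2 .$$
So $S$ and $M$ are convex and vanish at infinity, which implies
$$\int_0^\infty yS''\,dy=S(0),\qquad\int_0^\infty yM''\,dy=M(0).$$

One integration by parts in $x$ removes the second derivatives from $T'$:
$$T'=\iint\big(\partial_yb\cdot\nabla V-\partial_yV\operatorname{div}b\big).$$
Thus $|T'|\le\sqrt d\iint|Db||DV|\le(\frac d2M''S'')^{1/2}$. By Cauchy–Schwarz in $y$,
$$\int_0^\infty|T|\,dy\le\int_0^\infty y|T'|\,dy\le\Big(\frac d2M(0)S(0)\Big)^{1/2}\le\frac12S(0)+\frac d4M(0). \tag{13}$$

Now we use the equation. Since $\partial_yV=-\Lambda V$,
$$\partial_yV=\partial_tV+a\cdot\nabla V+\operatorname{div}J-P_yg .$$
In particular $V\in H^1(\mathbb R^{1+d})$ for each $y>0$, so $\iint\Phi_\delta'(V)(\partial_tV+a\cdot\nabla V)=0$. Therefore
$$-S'(y)=T(y)+\iint\Phi_\delta'(V)P_yg\le|T(y)|+\delta^{-1}\|v\|_2\|g\|_2 .$$
Integrate over $(0,\ell)$, and use (13) and $S(\ell)\le\|P_\ell v\|_2^2/(2\delta)$. ∎

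## 4. Regularity of bounded distributional solutions

We prove (4). It suffices to treat $\gamma\in(\frac12,1)$. Fix such a $\gamma$ and a bound $K$, and put $\sigma=1+\gamma$, so that $1<2\gamma<\sigma<2$. Constants may depend on $d,f,K,\gamma$.

Changing $f$ outside $[-K,K]$, we may assume that $f'$ is bounded and uniformly continuous. Let $\omega$ be its modulus of continuity. It is bounded, continuous and nondecreasing, with $\omega(0)=0$.

Let $\mathcal S$ be the set of distributional solutions of $\partial_tu+\operatorname{div}f(u)+\Lambda u=0$ on $(-1,1)\times\mathbb R^d$ with $|u|\le K$. The equation is invariant under $u\mapsto u_{z,r}:=u(z+r\,\cdot)$. Put $Q_r=(-r,r)\times B_r$ and
$$\|w\|_*^2=c_*\int_{-1}^1\int_{\mathbb R^d}\frac{w^2}{(1+|x|)^{d+\sigma}}\,dx\,dt,$$
with $c_*$ chosen so that $\|1\|_*=1$. Since $\sigma<2$, Cauchy–Schwarz gives
$$\Big\|\int\frac{|w(\cdot,x)|}{(1+|x|)^{d+1}}\,dx\Big\|_{L^2(-1,1)}\le C\|w\|_* . \tag{14}$$
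For $u\in\mathcal S$ and $c\in\mathbb R$, the function $w=u-c$ solves (10) with
$$a=f'(c),\qquad H=f(u)-f(c)-aw,\qquad|H|\le\omega(|w|)\,|w|. \tag{15}$$

**Lemma 4.1 (one-sided Caccioppoli inequality).** *There are $\delta,C_0>0$ with the following property. Let $u\in\mathcal S$ and $|c|\le K+1$, and suppose that $w=u-c\ge-\delta$ in $Q_1$. Then for all $\chi\in C_c^\infty(Q_1;[0,1])$ and $\ell>0$,*
$$\|\chi w\|_2^2\le C_0\iint_{\{0<\chi<1\}}w^2+C_0\|P_\ell(\chi w)\|_2^2+C_\chi\,\ell\,\|w\|_*^2, \tag{16}$$
$$\|P_\ell(\chi w)\|_{H^1(\mathbb R^{1+d})}\le C_{\chi,\ell}\|w\|_* . \tag{17}$$

*Proof.* The function $k(\tau)=(2+\tau)\Phi_1(\tau)/\tau^2$, with $k(0)=\frac12$, is continuous and positive on $[-1,\infty)$ and tends to $\infty$ as $\tau\to\infty$. Since $\omega$ is bounded and $\omega(0+)=0$, we can fix $\delta>0$ such that $d\,\omega(\delta|\tau|)^2\le k(\tau)$ for all $\tau\ge-1$. Equivalently,
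$$d\,\frac{\omega(|s|)^2s^2}{2\delta+s}\le\Phi_\delta(s)\qquad(s\ge-\delta). \tag{18}$$

The functions $v=\chi w\ge-\delta$ and $F=\chi H$ satisfy the equation of Lemma 3.2 with
$$g=(\partial_t\chi+a\cdot\nabla\chi)w+\nabla\chi\cdot H+[\Lambda,\chi]w .$$
The commutator $[\Lambda,\chi]$ is bounded on $L^2(\mathbb R^d)$, uniformly in $t$. This follows on the Fourier side from $\big||\xi|-|\xi'|\big|\le|\xi-\xi'|$ and Young's inequality, and it controls $[\Lambda,\chi](w1_{B_2})$. The remaining part equals $-\chi\Lambda(w1_{B_2^c})$ and is controlled by (14). Hence $\|g\|_2\le C_\chi\|w\|_*$. Applying $P_\ell$ to the equation for $v$ gives (17).

By (15) and (18), the integrand $\frac d2|F|^2/(2\delta+v)$ is at most $\frac12\Phi_\delta(v)$ where $\chi=1$. Where $0<\chi<1$ it is at most $Cw^2$. Also $\Phi_\delta(v)\ge v^2/C$, because $|v|\le2K+1$. Lemma 3.2 now gives (16). ∎

By (12), averaged over $t\in(-1,-\frac34)$, and by (14), there is a constant $C_1$ such that
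$$|w|+|\nabla_{t,x}w|\le C_1\|w\|_*\quad\text{on }\overline{Q_{1/2}} \tag{19}$$
whenever $w$ solves (10) on $(-1,1)\times\mathbb R^d$ with $H=0$ and $|a|\le\|f'\|_\infty$.

**Lemma 4.2 (decay).** *There are $\theta\in(0,\frac14)$ and $e_0>0$ with the following property. If $u\in\mathcal S$, $u\ge c-\delta/2$ in $Q_1$ and $e:=\|u-c\|_*\le e_0$, then some $c'\in\mathbb R$ satisfies*
$$|c'-c|\le C_1e,\qquad\|u_{0,\theta}-c'\|_*\le e/2 .$$

*Proof.* Fix $\theta$, to be chosen at the end. Suppose that there are counterexamples $(u_n,c_n)$ with $0<e_n\to0$. Along a subsequence, $c_n$ converges and $w_n=(u_n-c_n)/e_n$ converges weakly, for the norm $\|\cdot\|_*$, to some $w$ with $\|w\|_*\le1$.

In (15) we have $|H_n|/e_n\le\omega(e_n|w_n|)|w_n|$. This tends to $0$ in $L^1_{\rm loc}$, because the first factor is bounded and tends to $0$ locally in measure. Using (14) for the nonlocal term, we see that $w$ solves (10) with $H=0$. So $w$ satisfies (19).

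Set $c_n'=c_n+e_nw(0)$, $\tilde w_n=w_n-w(0)$ and $\tilde w=w-w(0)$. Then $\|\tilde w_n\|_*\le1+C_1$. For large $n$, Lemma 4.1 applies to $u_n-c_n'=e_n\tilde w_n$. By homogeneity, $\tilde w_n$ satisfies (16) and (17).

Passing to a subsequence, let $\nu$ be the weak limit of the measures $\tilde w_n^2\,dz$ on $Q_1$. We claim that
$$\nu\le C_0\,\tilde w^2\,dz. \tag{20}$$
Let $\Sigma\subset O\subset Q_1$ with $\Sigma$ compact and $O$ open. Choose $\chi\in C_c^\infty(O;[0,1])$ equal to 1 near $\Sigma$. For fixed $\ell$, the bound (17), Rellich's theorem and the decay of $p_\ell$ give $P_\ell(\chi\tilde w_n)\to P_\ell(\chi\tilde w)$ in $L^2(\mathbb R^{1+d})$. Letting $n\to\infty$ and then $\ell\to0$ in (16), we obtain
$$\nu(\Sigma)\le C_0\,\nu(O\setminus\Sigma)+C_0\int_O\tilde w^2\,dz .$$
Shrinking $O$ to $\Sigma$ proves (20).

A change of variables gives
$$e_n^{-2}\|(u_n)_{0,\theta}-c_n'\|_*^2=c_*\theta^{\sigma-1}\int_{-\theta}^\theta\int\frac{\tilde w_n^2}{(\theta+|x|)^{d+\sigma}}\,dx\,dt .$$
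The region $|x|>\frac12$ contributes at most $C\theta^{\sigma-1}$. In the region $|x|\le\frac12$ we have $|\tilde w|\le C_1(\theta+|x|)$. By (20) and $\sigma<2$, this region contributes at most $C\theta^\sigma$ in the limit.

The upper limit of the left side is therefore at most $C_2\theta^{\sigma-1}$, with $C_2$ independent of $\theta$ and of the sequence. Choosing $\theta$ with $C_2\theta^{\sigma-1}<\frac14$ gives a contradiction. ∎

Define $\alpha\in(0,\frac12)$ by $\theta^\alpha=\frac12$.

**Lemma 4.3.** *There is $e_1>0$ such that, if $u\in\mathcal S$, $u\ge c-\delta/4$ in $Q_1$ and $e:=\|u-c\|_*\le e_1$, then $\|u-c\|_{C^\alpha(Q_{1/2})}\le Ce$.*

*Proof.* For $z\in Q_{1/2}$ we have $u_{z,1/2}\in\mathcal S$ and $\|u_{z,1/2}-c\|_*\le C_3e$. Choose $e_1$ so that $C_3e_1\le e_0$ and $2C_1C_3e_1\le\delta/4$.

Starting from $c_0=c$, Lemma 4.2 inductively gives constants $c_k$ with
$$\|u_{z,\theta^k/2}-c_k\|_*\le2^{-k}C_3e,\qquad|c_{k+1}-c_k|\le2^{-k}C_1C_3e .$$
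Its one-sided hypothesis persists because $|c_k-c|\le\delta/4$.

Let $c_\infty(z)=\lim c_k$. Then $|c_\infty(z)-c|\le Ce$, and for $r\le\frac12$ the mean of $|u-c_\infty(z)|^2$ over $z+Q_r$ is at most $Ce^2r^{2\alpha}$. Campanato's criterion finishes the proof. ∎

We now remove the smallness assumption. For $0<r\le1$ let
$$\Omega(r)=\sup_{u\in\mathcal S}\ \operatorname*{ess\,osc}_{Q_r}u .$$

**Lemma 4.4.** *$\Omega(r)\to0$ as $r\to0$.*

*Proof.* Suppose that $\Omega_0:=\lim_{r\to0}\Omega(r)>0$.

*Step 1: blow-up near the infimum.* Choose elements of $\mathcal S$ whose oscillations on $Q_{n^{-3}}$ tend to $\Omega_0$. Their oscillations on $Q_{1/n}$ are at most $\Omega(1/n)$, so these also tend to $\Omega_0$.

Rescaling by $n^{-2}$ gives solutions $u_n$ on $(-n^2,n^2)\times\mathbb R^d$ whose oscillations on both $Q_{1/n}$ and $Q_n$ tend to $\Omega_0$. Along a subsequence, the essential infima on these two cylinders have a common limit $m$, and the essential suprema tend to $m+\Omega_0$.

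We have $\|u_n-m\|_*+\|u_n-m-\Omega_0\|_*\ge\Omega_0$. Passing to a subsequence, and replacing $(u,f)$ by $(-u,-f(-\,\cdot))$ if necessary, we may assume $\|u_n-m\|_*\ge\Omega_0/2$.

Choose Lebesgue points $z_n\in Q_{1/n}$ of $u_n$ with $u_n(z_n)\to m$. The function $r\mapsto\|(u_n)_{z_n,r}-m\|_*$ is continuous on $(0,1]$. It tends to $|u_n(z_n)-m|$ as $r\to0$, and its value at $r=1$ is at least $\Omega_0/2-o(1)$. These three facts hold because $|u_n|\le K$ and the weight in $\|\cdot\|_*$ is bounded and integrable.

Put $e=\min(e_1,\Omega_0/4)$. For large $n$ there is therefore $r_n\in(0,1)$ such that
$$\rho_n:=(u_n)_{z_n,r_n}-m\quad\text{satisfies}\quad\|\rho_n\|_*=e .$$
Moreover $\rho_n\ge-o(1)$ on $Q_{n-1}$. By Lemma 4.3, $\rho_n$ is bounded in $C^\alpha(Q_{1/2})$. Also $\rho_n(0)\to0$.

*Step 2: the limit.* Let $a=f'(m)$, and let $H_n$ be given by (15) with $c=m$. Along a subsequence, $\rho_n\to\rho$ and $H_n\to H$ weakly-$*$ in $L^\infty((-1,1)\times\mathbb R^d)$, and uniformly on $Q_{1/2}$. The negative part of $\rho_n$ tends to zero locally uniformly, so $|\rho_n|\to\rho$ weakly-$*$ as well.

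The pair $(\rho,H)$ solves (10). It satisfies $|H|\le\|\omega\|_\infty\rho$ almost everywhere, and $|H|\le\omega(\rho)\rho$ in $Q_{1/2}$. Hence
$$0\le\rho(z)\le C|z|^\alpha,\qquad|H(z)|\le\omega_1(|z|)\rho(z), \tag{21}$$
where $\omega_1$ is bounded and nondecreasing with $\omega_1(0+)=0$. Finally $\rho\not\equiv0$, because $\rho_n^2\le2K|\rho_n|$ and $\|\rho_n\|_*=e$.

*Step 3: such a limit cannot exist.* Apply (11) with $(t_0,x_0)=(2,0)$. By (9) and (21), the nonnegative function $\psi(t)=\int\rho\varphi\,dx$ satisfies $|\psi'|\le C\psi$ on $(-1,1)$. It is not identically zero, so it is positive. Thus $\rho(t,\cdot)\not\equiv0$ for almost every $t$.

Next apply (11) with $(t_0,x_0)=(0,0)$. The function
$$\phi(s)=\int\rho(-s,y-as)\,p_s(y)\,dy\qquad(0<s<1)$$
is positive almost everywhere and has a locally absolutely continuous representative. By (9) and (21),
$$s|\phi'(s)|\le C\phi(s)\,\sup_y\frac{s\,\omega_1(C(s+|y|))}{s+|y|}=C\phi(s)\,\sup_{L\ge1}\frac{\omega_1(CLs)}L .$$
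The last supremum tends to $0$ as $s\to0$. Gronwall's lemma therefore gives $\phi(s)\ge c\,s^{\alpha/2}$ for small $s$, with $c>0$. But (21) also gives
$$\phi(s)\le C\int(s+|y|)^\alpha p_s(y)\,dy\le Cs^\alpha,$$
a contradiction. ∎

By translation and scaling, every $u\in\mathcal S$ now has a continuous representative.

**Lemma 4.5.** *$\Omega(r)\le Cr^\gamma$.*

*Proof.* Suppose not. Taking near-maximizers of $r^{-\gamma}\Omega(r)$ on $[1/n,1]$, we find $r_n\to0$ such that, with $\Omega_n=\Omega(r_n)$,
$$r_n^{-\gamma}\Omega_n\to\infty,\qquad\Omega(Lr_n)\le2L^\gamma\Omega_n\quad(1\le L\le1/r_n).$$
By Lemma 4.4, $\Omega_n\to0$. Choose $u_n\in\mathcal S$ with oscillation at least $\Omega_n/2$ on $Q_{r_n}$, and set
$$w_n(z)=\frac{u_n(r_nz)-u_n(0)}{\Omega_n},\qquad|t|<1/r_n .$$
For large $n$ we have $|w_n(z)|\le2(1+|z|)^\gamma$. In $Q_{1/r_n}$ this follows from the choice of $r_n$. Elsewhere it follows from $2K/\Omega_n\le r_n^{-\gamma}$.

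Since $2\gamma<\sigma$, Lemma 4.3 applies to $(u_n)_{0,4r_n}$ with $c=u_n(0)$ and $e\le C\Omega_n$. Hence $w_n$ is bounded in $C^\alpha(Q_2)$. A subsequence converges locally weakly-$*$, and uniformly on $Q_1$, to a function $w$ with oscillation at least $\frac12$ on $Q_1$.

By (15) and the growth bound, $w$ solves (10) on $\mathbb R^{1+d}$ with $H=0$ and some $a$. Differentiating (12) and using (9) gives
$$|\nabla_{t,x}w(t_0,x_0)|=O\big((t_0-t)^{\gamma-1}\big)\quad\text{as }t\to-\infty .$$
So $w$ is constant, a contradiction. ∎

If $u$ is a solution on $(0,\infty)\times\mathbb R^d$ with $|u|\le K$, then $u_{(t,x),t}\in\mathcal S$. Lemma 4.5 therefore proves (4).

## 5. Uniqueness

**End of the proof of Theorem B.** Let $u$ be a bounded weak solution. By (E), it suffices to prove (3).

Let a superscript $\varepsilon$ denote mollification in $x$ by a standard kernel supported in $B_\varepsilon$. By (2), $u^\varepsilon$ is Lipschitz on $[0,\infty)\times\mathbb R^d$ with $u^\varepsilon(0)=u_0^\varepsilon$, and
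$$\partial_tu^\varepsilon+\operatorname{div}f(u^\varepsilon)+\Lambda u^\varepsilon=\operatorname{div}\mathcal R_\varepsilon,\qquad\mathcal R_\varepsilon=f(u^\varepsilon)-f(u)^\varepsilon .$$
For $\eta,q,\varphi$ as in (3), multiplication by $\eta'(u^\varepsilon)\varphi$ gives
$$\iint\Big(\eta(u^\varepsilon)\partial_t\varphi+q(u^\varepsilon)\cdot\nabla\varphi-\varphi\,\eta'(u^\varepsilon)\Lambda u^\varepsilon\Big)+\int\eta(u_0^\varepsilon)\varphi(0)=\iint\mathcal R_\varepsilon\cdot\nabla\big(\eta'(u^\varepsilon)\varphi\big). \tag{22}$$

For $0<\varepsilon\le\infty$ define
$$\mathcal E_\varepsilon[u](t,x)=\int_{|h|<\varepsilon}\frac{|u(t,x+h)-u(t,x)|^2}{|h|^{d+1}}\,dh .$$
Both $|\mathcal R_\varepsilon|$ and $\varepsilon|\nabla u^\varepsilon|$ are at most $C\varepsilon^{-d}\int_{|h|<\varepsilon}|u(t,x+h)-u(t,x)|\,dh$. Hence
$$|\mathcal R_\varepsilon||\nabla u^\varepsilon|\le C\,\mathcal E_\varepsilon[u].$$
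Also $\mathcal R_\varepsilon\to0$ in $L^1_{\rm loc}$. By dominated convergence, the right side of (22) tends to zero whenever $\mathcal E_\infty[u]$ is integrable on $\operatorname{supp}\varphi$.

By (4) with $\gamma>\frac12$, this is the case when $\varphi$ is supported in $\{t>0\}$. For such $\varphi$, take $\eta(s)=s^2/2$ and use the identity
$$u^\varepsilon\Lambda u^\varepsilon=\Lambda\big((u^\varepsilon)^2/2\big)+\tfrac12c_{d,1}\,\mathcal E_\infty[u^\varepsilon].$$
Fatou's lemma yields
$$\frac{c_{d,1}}2\iint\mathcal E_\infty[u]\,\varphi\le\iint\Big(\frac{u^2}2(\partial_t\varphi-\Lambda\varphi)+q(u)\cdot\nabla\varphi\Big).$$
Choose $\varphi=\vartheta_k(t)\xi(x)$, where $\xi\ge0$, $\vartheta_k\uparrow1_{(0,T)}$ and $\|\vartheta_k'\|_{L^1}\le2$. The right side stays bounded. Thus $\mathcal E_\infty[u]$ is integrable on every set $(0,T)\times B_L$, up to the initial time.

The right side of (22) therefore tends to zero for every $\varphi$ allowed in (3). Convexity gives
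$$\eta'(u^\varepsilon)\Lambda_{\le r}u^\varepsilon\ge\Lambda_{\le r}\,\eta(u^\varepsilon).$$
Insert this in (22), move $\Lambda_{\le r}$ onto $\varphi$, and let $\varepsilon\to0$. Bounded convergence gives (3). ∎

**Proof of Corollary C.** Theorems A and B leave two classical cases. Let $w$ be the difference of two bounded weak solutions. Since $\Lambda^\lambda:W^{2,1}\to L^1$ is bounded, we may test its equation with the fractional heat kernel, so Duhamel's formula holds.

If $f$ is affine, $w$ solves a constant-coefficient linear equation with zero datum, so $w=0$. If $\lambda>1$, then
$$\|w(t)\|_\infty\le C\int_0^t(t-s)^{-1/\lambda}\|w(s)\|_\infty\,ds .$$
The kernel is locally integrable, so again $w=0$. ∎

## 6. Proof of Theorem D

For $\zeta$ in the upper half-plane, put
$$L(\zeta)=\log\frac{\zeta-1}{\zeta+1}\quad(0<\operatorname{Im}L<\pi),\qquad\Psi=-\frac{2i}{\pi^2}\,L\,(L-i\pi).$$
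The function $\Psi$ is holomorphic. It is $O(1/|\zeta|)$ at infinity, and its only boundary singularities are of squared logarithmic size at $\pm1$. So it belongs to the Hardy space $H^2$.

Let $l(x)=\log|(x-1)/(x+1)|$. On the real axis, $L=l$ for $|x|>1$ and $L=l+i\pi$ for $|x|<1$. In both cases
$$\Psi=\frac2\pi\operatorname{sgn}(1-x^2)\,l-\frac{2i}{\pi^2}\,l^2=U-\frac i2U^2 .$$
Hence $\mathcal HU=-U^2/2$, where $\mathcal H$ is the Hilbert transform. Since $\Lambda=\partial_x\mathcal H$, we obtain
$$\partial_x(U^2/2)+\Lambda U=0\quad\text{in }\mathcal D'(\mathbb R).$$
The singularities of $U$ are logarithmic and $U=O(1/|x|)$ at infinity, so $U\in L^p$ for $1<p<\infty$.

A second solution comes from the standard vanishing viscosity construction (compare [5]). Take $U_k\in C_c^\infty$ with $U_k\to U$ in $L^2$ and $\|U_k\|_p\le\|U\|_p$ for all $p$. Let $u_k$ be the smooth solution with datum $U_k$ of the equation with added viscosity $k^{-1}\partial_x^2$. Multiplying by $|u_k|^{p-2}u_k$ gives
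$$\|u_k(t)\|_p\le\|U\|_p\quad(2\le p<\infty),\qquad2\int_0^\infty\|\Lambda^{1/2}u_k(t)\|_{L^2}^2\,dt\le\|U\|_{L^2}^2 .$$
Also $\partial_tu_k$ is bounded in $L^\infty_tH^{-2}_x$. By the Aubin–Lions lemma, a subsequence converges in $L^2_{\rm loc}([0,\infty)\times\mathbb R)$ to a weak solution with datum $U$ that obeys the same bounds.

The stationary solution $U$ is not constant, so it violates the second bound. The two solutions are therefore distinct. ∎
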